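\documentclass[12pt]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\mc}{\mathbb{C}}
\newcommand{\mb}{\mathbb{B}}
\newcommand{\md}{\mathbb{D}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\begin{itemize}\item #1\end{itemize}}

\begin{document}
\title[Zero mass and Hilbert's lemniscate theorem]
{Zero Monge-Amp\`ere mass and Hilbert's lemniscate theorem in several variables}
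\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a continuous plurisubharmonic metric on an ample line bundle over an $n$-dimensional projective manifold can be approximated by metrics defined by exactly $n$ holomorphic sections, uniformly on every compact set disjoint from the support of its Monge-Amp\`ere measure. This gives Hilbert's lemniscate theorem in $\mc^n$: every polynomially convex compact set is approximated by full preimages of the polydisc under regular polynomial endomorphisms. It also shows that every continuous plurisubharmonic solution of $(dd^cu)^n=0$ on a ball is a locally uniform limit of real analytic solutions. Finally, for every function in the Cegrell class we express the residual Monge-Amp\`ere mass as a limit of normalized degrees of holomorphic maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Monge-Amp\`ere measure of a plurisubharmonic (psh) function is a transcendental counterpart of the zero cycle of a holomorphic map. If $F:\Omega\to\mc^n$ is holomorphic on a domain $\Omega\subset\mc^n$ and has isolated zeros, then
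\begin{equation}\label{eq:PL}
(dd^c\log|F|)^n=\sum_{F(a)=0}\mathrm{mult}_a(F)\,\delta_a,
\qquad dd^c=\tfrac{i}{\pi}\partial\dbar .
\end{equation}
Accordingly, the residual mass $\nu_n(\varphi)=(dd^c\varphi)^n(\{0\})$ of a psh function plays the role of a multiplicity, and the Lelong number $\nu_1(\varphi)$ that of an order of vanishing.

Two conjectures asked how far this analogy goes (see \cite[Questions 7 and 8]{DGZ}). The zero mass conjecture of Guedj and Rashkovskii predicted that $\nu_1(\varphi)=0$ implies $\nu_n(\varphi)=0$. Demailly's stronger conjecture predicted that $\nu_n(\varphi)$ is the limit of the normalized multiplicities of the multiplier ideals of $k\varphi$. Deng, Li, Liu, Wang and Zhou \cite{DLLWZ} proved a generic version of the first conjecture, and proved the conjecture itself when the log truncated threshold is finite. Both conjectures are false in general: the second was disproved by C.~Li \cite{Li}, and the first by L.~Li and Xia \cite{LX}.

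The example of Li and Xia still comes from holomorphic maps. Away from the origin it is a locally uniform limit of functions $2^{-j}\log|H_j|$, where $H_j:\mc^2\to\mc^2$ has degree $4^j$, and its residual mass is the limit of the normalized degrees. This leads to a more basic question. By \eqref{eq:PL}, a map to $\mc^n$ without zeros produces a function with zero mass. \emph{Is every continuous psh function with zero mass a limit of functions $\frac1k\log|F|$, where $F$ is a map to $\mc^n$ without zeros?} For the Green function of a compact set and polynomial maps $F$, this is the problem of extending Hilbert's lemniscate theorem to several variables, studied in \cite{BLL} and \cite{Ni09}. We show that the answer is positive, both locally and globally.

Unless stated otherwise, $n\geq2$. Let $X$ be a connected projective manifold of dimension $n$, and let $L$ be a line bundle on $X$ with a smooth metric $h_0$ whose first Chern form $\beta$ is K\"ahler. For a bounded $\beta$-psh function $\varphi$ and a tuple $s=(s_1,\dots,s_m)$ of sections of $L^k$ we write
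\[
\MA(\varphi)=(\beta+dd^c\varphi)^n,\qquad
|s|_\varphi=\Big(\sum_j|s_j|^2_{h_0^k}\Big)^{1/2}e^{-k\varphi}.
\]
Our main result is as follows.

\begin{thm}\label{thm:main}
Let $\varphi$ be a continuous $\beta$-psh function on $X$, let $S\subset X$ be a compact set disjoint from $\supp\MA(\varphi)$, and let $\eps>0$. Then there are arbitrarily large integers $k$ and sections $s_1,\dots,s_n\in H^0(X,L^k)$, with finitely many common zeros, such that
\[
|s|_\varphi\leq e^{\eps k}\quad\text{on }X,
\qquad
|s|_\varphi\geq e^{-\eps k}\quad\text{on }S.
\]
\end{thm}

Conversely, if such sections exist for every $\eps$, then $\MA(\varphi)=0$ in the interior of $S$, by \eqref{eq:PL} and the Bedford-Taylor convergence theorem. With an unrestricted number of sections the approximation is classical and needs no hypothesis on $\MA(\varphi)$. With $n$ sections there are $k^n\int_X\beta^n$ common zeros, and the difficulty is to keep every one of them out of $S$.

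We outline the proof. We first replace $\varphi$ by a smooth potential whose K\"ahler form $\omega$ has very small volume near $S$. At each point near $S$, the form $\omega$ is then much smaller than $\beta$ in some direction. We next choose $n-1$ sections whose zero curve $\Gamma$ is uniformly transverse in the sense of Donaldson \cite{Do} and Auroux \cite{Au}, and does not stay orthogonal to that direction. It is essential that the constants depend only on $n$, and we obtain this from the Lov\'asz local lemma. It follows that, near $S$, the restriction $\omega|_\Gamma$ has a uniformly small potential. We extend this potential to an exponentially thin tube around $\Gamma$, which gives a flat metric on $L$ there. The last section is built from a nowhere vanishing section on the tube, by the method of Duval and Sibony \cite{DS} (see also \cite{Gu}).

We now state the consequences. A polynomial map $P=(P_1,\dots,P_n):\mc^n\to\mc^n$ of degree $d$ is called \emph{regular} if the homogeneous parts of degree $d$ of its components vanish simultaneously only at $0$. Equivalently, $P$ extends to an endomorphism of $\pp^n$. Put $\|P\|=\max_j|P_j|$. For a compact set $K\subset\mc^n$, let $V_K$ be its pluricomplex Green function with pole at infinity.

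\begin{thm}\label{thm:lemniscate}
Let $K\subset\mc^n$ be a nonempty polynomially convex compact set and let $U$ be an open neighborhood of $K$. There is a regular polynomial map $P:\mc^n\to\mc^n$ such that
\[
K\subset\{z\in\mc^n:\|P(z)\|<1\}\subset\{z\in\mc^n:\|P(z)\|\leq1\}\subset U.
\]
If $V_K$ is continuous, then it is a uniform limit on $\mc^n$ of functions $\frac1d\log^+\|P\|$, with $P$ regular of degree $d\to\infty$.
\end{thm}

For $n=1$ this is the theorem of Hilbert \cite{Hi}. Bloom, Levenberg and Lyubarskii \cite{BLL} proved it for circled sets in $\mc^2$. Nivoche \cite{Ni09} obtained a version in all dimensions in which almost all zeros of $P$ lie near $K$. In that version, as for the special polyhedra of Bishop \cite{Bi}, the set $\{\|P\|<1\}$ may have further components, which are discarded. To our knowledge it was open whether they can be avoided. Their absence allows us to iterate the map, and so to extend to $\mc^n$ the one-variable results of \cite{Lin} and \cite{BKS} on the shapes of Julia sets.

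\begin{cor}\label{cor:julia}
For $K$ and $U$ as in Theorem \ref{thm:lemniscate}, there is a regular polynomial map $f$ of degree at least two whose filled Julia set $K_f$ satisfies $K\subset K_f\subset U$.
\end{cor}

The local form of Theorem \ref{thm:main} is the following.

\begin{thm}\label{thm:local}
Let $u$ be a continuous psh function on a pseudoconvex Runge domain $\Omega\subset\mc^n$. There are polynomial maps $F_j:\mc^n\to\mc^n$ and integers $k_j\to\infty$ such that $u_j=k_j^{-1}\log|F_j|$ tends to $u$ locally uniformly on $\Omega\setminus\supp(dd^cu)^n$, and $\max\{u_j,u\}$ tends to $u$ locally uniformly on $\Omega$.

In particular, if $(dd^cu)^n=0$, then on every relatively compact open subset of $\Omega$ the function $u$ is a uniform limit of real analytic psh solutions of the same equation.
\end{thm}

The approximating solutions are harmonic along the algebraic curves contained in the fibers of $[F_j]$, the induced rational map to $\pp^{n-1}$. By contrast, Dujardin \cite{Du} constructed solutions $u$ of class $C^{1,\alpha}$ in $\mc^2$ for which the support of $dd^cu$ is nonempty and contains no holomorphic disc. Similarly, weak geodesics between smooth K\"ahler potentials need not be smooth \cite{LV}, but they are limits of real analytic solutions of the geodesic equation in its complex form.

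\begin{cor}\label{cor:geodesic}
Let $n=\dim X\geq1$ and $A=\{t\in\mc:|\log|t||<a\}$. Let $\Phi$ be a continuous $\beta$-psh function on $X\times A$ with $(\beta+dd^c\Phi)^{n+1}=0$. For every open set $A'\Subset A$, the function $\Phi$ is a uniform limit on $X\times A'$ of solutions of the same equation of the form $\frac1k\log|s_t(x)|_{h_0^k}$, where $s_t\in H^0(X,L^k)^{\oplus(n+1)}$ is a Laurent polynomial in $t$ that defines a finite morphism $X\to\pp^n$ for each $t\in A'$.
\end{cor}

These approximants need not be rotation invariant, nor strictly positive on the fibers.

Finally we return to the residual mass. Let $\mb^n_r$ be the ball of radius $r$ about $0$, let $\mb^n=\mb^n_1$, and let $\mathcal E(\mb^n)$ be the Cegrell class \cite{Ce}.

\begin{defn}
For $\varphi\in\mathcal E(\mb^n)$ and $0<r<1$, let $D_r(\varphi)$ be the supremum of $c^n\deg F$ over all $c>0$ and all holomorphic maps $F:\mb^n\to\mb^n$ such that
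\[
F\neq0\quad\text{and}\quad c\log|F|\geq\varphi-1\qquad\text{everywhere on }\mb^n\setminus\mb^n_r .
\]
Here $\deg F$ is the number of zeros of $F$, counted with multiplicity.
\end{defn}

\begin{thm}\label{thm:mass}
For every $\varphi\in\mathcal E(\mb^n)$,
\[
\nu_n(\varphi)=\lim_{r\to0}D_r(\varphi).
\]
Suppose in addition that $e^\varphi$ is continuous and vanishes exactly at $0$, and that $(dd^c\varphi)^n$ is carried by $0$. Then $\varphi$ is a locally uniform limit on $\mb^n\setminus\{0\}$ of functions $k_j^{-1}\log|F_j|$, where $F_j:\mc^n\to\mc^n$ is a polynomial map with $(\nu_n(\varphi)+o(1))k_j^n$ zeros in $\mb^n_{1/2}$.
\end{thm}

If $c\log|F|\geq\varphi-1$ holds on the whole ball and $F(0)=0$, then $\nu_1(\varphi)\geq c$. The example of \cite{LX} therefore shows that the small balls $\mb_r^n$ cannot be omitted. Note that the zeros in Theorem \ref{thm:mass} tend to the origin; we do not assert that they lie at the origin. The closest earlier results are those of Nivoche \cite{Ni04} and Poletsky \cite{Po}, who approximated relative extremal functions by multipole Green functions in order to prove Zakharyuta's conjecture. Here the multipole Green function is replaced by the logarithm of a single map to $\mc^n$.

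In \S\ref{sec:smooth} we construct the smooth potentials, in \S\ref{sec:curve} the curve, and in \S\ref{sec:flat} the flat metric. Theorem \ref{thm:main} is proved in \S\ref{sec:last}. We deduce Theorems \ref{thm:lemniscate} and \ref{thm:local} and the two corollaries in \S\ref{sec:appl}, and Theorem \ref{thm:mass} in \S\ref{sec:mass}. For standard pluripotential theory we refer to \cite{Dem}, \cite{GZ} and \cite{Kl}.

\section{Smooth potentials with almost zero mass}\label{sec:smooth}

We approximate $\varphi$ by solutions of Monge-Amp\`ere equations with a large exponent, in the manner of Berman \cite{Be}. The auxiliary potential $\tau$ below will be needed only in \S\ref{sec:last}.

\begin{prop}\label{prop:smooth}
Let $\varphi,S,\eps$ be as in Theorem \ref{thm:main}. There are an open set $W\supset S$, a number $\gamma>0$ and a smooth strictly $\beta$-psh function $\tau$ with $|\tau-\varphi|\leq\eps$, such that for every $\delta>0$ there is a smooth strictly $\beta$-psh function $\psi$ satisfying
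\begin{enumerate}
\item $|\psi-\varphi|\leq\eps$ on $X$;
\item $\tau-\psi\leq-\gamma$ on $S$, and $\tau-\psi\geq\gamma$ on $X\setminus W$;
\item $\MA(\psi)<\delta\beta^n$ on $\overline W$.
\end{enumerate}
\end{prop}

\begin{proof}
Every $\beta$-psh function is a decreasing limit of smooth strictly $\beta$-psh functions \cite{GZ}. By Dini's theorem there is such a function $\varphi_0$ with $|\varphi_0-\varphi|\leq\eps/4$. Cover $\supp\MA(\varphi)$ by finitely many closed coordinate balls disjoint from $S$. Let $K$ be their union and $K'$ the union of the corresponding open balls. Put $W=X\setminus K$, so that $\overline W\cap K'=\emptyset$.

Choose nonzero functions $0\leq\chi_j\in C_c^\infty(K')$ increasing to $1$ on $K'$. By the Aubin-Yau theorem \cite{Yau} there are smooth strictly $\beta$-psh solutions of
\begin{equation}\label{eq:AY}
\MA(\psi_j)=e^{j(\psi_j-\varphi_0)}\big(\chi_j+e^{-j^2}\big)\MA(\varphi_0).
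\end{equation}
At a minimum point of $\psi_j-\varphi_0$ we have $\MA(\psi_j)\geq\MA(\varphi_0)$. Hence
\begin{equation}\label{eq:lower}
\psi_j\geq\varphi_0-j^{-1}\log2\quad\text{on }X.
\end{equation}
Integrating \eqref{eq:AY} gives, for $j\geq i$,
\[
\int_X(\psi_j-\varphi_0)^+\chi_i\,\MA(\varphi_0)\leq\frac1j\int_X\beta^n .
\]
The $\beta$-psh functions with supremum $0$ form a compact subset of $L^1(X)$. So the case $i=1$ shows that $\sup_X\psi_j$ is bounded above, and $(\psi_j)$ is relatively compact in $L^1(X)$. Every $\beta$-psh cluster point is at most $\varphi_0$ almost everywhere on $K'$, hence everywhere on $K'$. The same holds on $K$, because a ball is not thin at its boundary points. Hartogs' lemma now gives
\begin{equation}\label{eq:upper}
\limsup_{j\to\infty}\max_K(\psi_j-\varphi_0)\leq0 .
\end{equation}
For large $j$ we thus have $\psi_j\leq\varphi+\eps$ on $\supp\MA(\varphi)$. By the domination principle \cite[Corollary 2.5]{BEGZ}, this inequality holds on $X$. Together with \eqref{eq:lower}, this proves (1) for $\psi=\psi_j$. Since $\chi_j=0$ on $\overline W$, equation \eqref{eq:AY} then shows that $\MA(\psi_j)/\beta^n\to0$ uniformly on $\overline W$. This proves (3) for large $j$.

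Choose $b\in C_c^\infty(W)$ with $b=1$ on $S$. Fix $0<\gamma<\eps/4$ such that
\[
\beta+dd^c(\varphi_0+4\gamma b)\geq\tfrac12(\beta+dd^c\varphi_0).
\]
At a minimum point of $\psi_j-\varphi_0-4\gamma b$ we have $\MA(\psi_j)\geq2^{-n}\MA(\varphi_0)$. For large $j$ this point is therefore outside $W$, where $b=0$. By \eqref{eq:lower} the minimum is at least $-j^{-1}\log2$. So for large $j$ we have $\psi_j\geq\varphi_0+3\gamma$ on $S$, while $\psi_j\leq\varphi_0+\gamma$ on $K$ by \eqref{eq:upper}. Thus (2) holds with $\tau=\varphi_0+2\gamma$.
\end{proof}

\section{A curve that follows the degenerate directions}\label{sec:curve}

In this section $\psi$ is a smooth strictly $\beta$-psh function and $\omega=\beta+dd^c\psi$. We give $X$ the K\"ahler metric associated with $\omega$, normalized so that $\frac12dd^c|z|^2$ corresponds to the Euclidean metric. We write $d_k$ for $\sqrt k$ times the distance and $B_k(x,R)$ for the balls of $d_k$. The unit disc is denoted by $\md$.

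\begin{prop}\label{prop:curve}
There is a constant $C_0$, depending only on $n$, with the following property. Suppose that $\omega^n<\kappa^n\beta^n$ on a compact set $E\subset X$, where $\kappa>0$. Then for every large $k$ there are $s\in H^0(X,L^k)^{\oplus(n-1)}$ and a real function $\rho\in C^\infty(X)$ such that the following hold, with all constants independent of $k$.
\begin{enumerate}
\item $|s|_\psi\leq C$, and $\Gamma=\{s=0\}$ is a smooth curve. There is $c_0>0$ such that $d_k(x,\Gamma)\leq C|s(x)|_\psi$ whenever $|s(x)|_\psi<c_0$.
\item Every $y\in\Gamma$ is the center of a holomorphic chart $(t,w):U_y\xrightarrow{\sim}\md\times\md^{n-1}$ with $B_k(y,c_0)\subset U_y\subset B_k(y,1)$. On $U_y$, the metric $k\omega$ is uniformly equivalent to the Euclidean metric of the chart, $C^{-1}|w|\leq|s|_\psi\leq C|w|$, and $\omega$ has a potential of size $O(1/k)$.
\item For $0\leq j\leq3$, the derivatives of order $j$ of $k\rho$ and of $|s|_\psi^2$ are $O(k^{j/2})$.
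\item For every $x\in\Gamma\cap E$, we have $\omega\leq dd^c\rho+C_0\kappa\beta$ on $T_x\Gamma$.
\end{enumerate}
\end{prop}

We recall the tools that we need. The first collects two standard estimates for $\dbar$. Part (a) is the H\"ormander-Demailly theorem \cite[Chapter VIII]{Dem}, and part (b) follows from the Bochner-Martinelli formula applied after a cutoff.

\begin{lem}\label{lem:dbar}
\textup{(a)} Let $(Y,\omega)$ be a K\"ahler manifold which is Stein or projective. Let $H$ be a line bundle with a continuous Hermitian metric such that the first Chern current of $H\otimes K_Y^{-1}$ is at least $\omega$. Then every smooth $\dbar$-closed $H$-valued $(0,1)$-form $\alpha\in L^2$ equals $\dbar G$ for a smooth section $G$ with $\|G\|_{L^2}\leq C\|\alpha\|_{L^2}$, where $C$ is an absolute constant.

\textup{(b)} Every smooth function $G$ on $\md^n$ satisfies $|G(0)|\leq C(\|G\|_{L^2}+\sup|\dbar G|)$, where $C$ depends only on $n$.
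\end{lem}

The second is the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}.

\begin{lem}\label{lem:LLL}
Consider finitely many events of probability at most $\mathsf p$, each mutually independent of all the others except at most $D$ of them. If $e\,\mathsf p\,(D+1)\leq1$, then with positive probability none of them occurs.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
In this proof $c$ and $C$ denote positive constants \emph{depending only on $n$}. The threshold for $k$ may depend on all the data. We proceed in four steps.

\step{Step 1. Peak sections.}

At each $p\in X$ choose holomorphic coordinates $z$ centered at $p$ and a local frame $e_p$ of $L$ with $|e_p|^2_\psi=\exp(-|z|^2+O(|z|^3))$, with bounds uniform in $p$. After a unitary change of coordinates, $\beta(p)$ is diagonal and its largest eigenvalue with respect to $\omega(p)$ belongs to the direction $z_1$. We call $\zeta=\sqrt k\,z$ the rescaled coordinates at $p$. On $\{|\zeta|\leq k^{1/10}\}$ we have $|e_p^k|_\psi=(1+o(1))e^{-|\zeta|^2/2}$, and $d_k$ is $1+o(1)$ times the Euclidean distance, uniformly in $p$.

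For a multi-index $a$ with $|a|\leq2$, multiply $\zeta^ae_p^k$ by a standard cutoff function which equals $1$ for $|\zeta|\leq\frac12k^{1/10}$ and vanishes for $|\zeta|\geq k^{1/10}$. The $\dbar$ of this section is $O(k^{-\infty})$, that is, smaller than every power of $k$. By Lemma \ref{lem:dbar}, a correction which is uniformly $O(k^{-\infty})$ turns it into a holomorphic section $\sigma_{p,a}$ of $L^k$. In particular,
\begin{equation}\label{eq:peak}
|\sigma_{p,a}(x)|_\psi\leq Ce^{-d_k(p,x)^2/4}+O(k^{-\infty}),
\qquad
\sigma_{p,a}/e_p^k=\zeta^a+O(k^{-\infty})\ \text{ on }|\zeta|\leq4 .
\end{equation}

Let $\Lambda\subset X$ be a maximal $\frac12$-separated set for $d_k$. It has $O(k^n)$ points, and the sets $\{|\zeta|<1\}$ about its points cover $X$. For $1\leq R\leq k^{1/5}$, comparison of volumes shows that a ball $B_k(x,R)$ contains at most $CR^{2n}$ points of $\Lambda$. Put
\[
s_j=\sum_{p\in\Lambda}\sum_{|a|\leq2}c_{j,p,a}\,\sigma_{p,a},\qquad 1\leq j\leq n-1,
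\]
where the $c_{j,p,a}$ are independent and uniformly distributed in $\md$.

Fix $R\geq1$, to be chosen below in terms of $n$. For $p\in\Lambda$ let $s^{p}$ be the partial sum over the points of $\Lambda$ at $d_k$-distance at most $R$ from $p$. In the rescaled coordinates at $p$ write $s=fe_p^k$ and $s^p=f^pe_p^k$. By \eqref{eq:peak}, for all values of the coefficients and all large $k$,
\begin{equation}\label{eq:tail}
|s|_\psi\leq C\ \text{ on }X,\qquad
|f|+|f^p|\leq C\ \text{ and }\ |f-f^p|\leq Ce^{-R}\ \text{ on }|\zeta|\leq4 .
\end{equation}
By Cauchy's estimates, bounds of the same form hold on $\{|\zeta|\leq3\}$ for the derivatives of $f$, $f^p$ and $f-f^p$ of any fixed order.

\step{Step 2. Choice of the coefficients.}

For a holomorphic map $f$ from an open subset of $\mc^n$ to $\mc^{n-1}$, define a holomorphic vector field $\xi$ and holomorphic functions $J,J'$ by
\[
\ell(\xi)=\det(df_1,\dots,df_{n-1},\ell)\ \text{ for all covectors }\ell,
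\qquad J=d\zeta_1(\xi),\qquad J'=dJ(\xi).
\]
The field $\xi$ lies in $\ker df$, and it is nonzero exactly where $df$ has rank $n-1$. The values of $J$ and $J'$ are polynomials in the $2$-jet of $f$. Let $\Sigma$ be the algebraic set $\{f=0,\ J=J'=0\}$ in the space of $2$-jets.

Up to sign, $J$ is the determinant of $(\partial f_j/\partial\zeta_l)_{l\geq2}$, which is an irreducible polynomial. The jet at $0$ of $(\zeta_1-\zeta_2^2,\zeta_3,\dots,\zeta_n)$ has $J=0$ and $J'\neq0$. Since $J$ and $J'$ do not involve the value of $f$, it follows that $\Sigma$ has codimension $n+1$. Hence, inside a fixed bounded set, the $\eta$-neighborhood of $\Sigma$ has volume at most $C\eta^{2n+2}$ for $0<\eta<1$. (By Lelong's lower bound for the volume of an analytic set in a ball, a bounded part of $\Sigma$ is covered by $O(\eta^{-2\dim\Sigma})$ balls of radius $\eta$.)

Let $A_p$ be the event that the $2$-jet of $f^p$ at some point of $\{|\zeta|\leq2\}$ is within distance $2\eta$ of $\Sigma$. Fix such a point $\zeta$, and condition on all coefficients not attached to $p$. By \eqref{eq:peak}, the jet at $\zeta$ is an affine function of the coefficients $c_{j,p,a}$, and its linear part tends to the isomorphism that sends a polynomial map of degree at most two to its $2$-jet at $\zeta$. So the law of this jet has density at most $C$. The jet is also bounded, and $C$-Lipschitz in $\zeta$. Using an $\eta$-net of $\{|\zeta|\leq2\}$ with at most $C\eta^{-2n}$ points, we get
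\[
\mathrm{Prob}(A_p)\leq C\eta^{-2n}\eta^{2n+2}=C\eta^2 .
\]
The event $A_p$ is independent of the family of all $A_{p'}$ with $d_k(p,p')>2R$. There are at most $CR^{2n}$ other events. Thus Lemma \ref{lem:LLL} applies with $\eta=cR^{-n}$, and we fix coefficients for which no $A_p$ occurs.

Now choose $R$, depending only on $n$, so large that by \eqref{eq:tail} the $2$-jets of $f$ and $f^p$ differ by less than $cR^{-n}=\eta$ on $\{|\zeta|\leq2\}$. The jets of $f$ on this ball then lie in a compact set which is disjoint from $\Sigma$ and depends only on $n$. Therefore, for every $p\in\Lambda$,
\begin{equation}\label{eq:trans}
|f|^2+|J|^2+|J'|^2\geq c\quad\text{on }|\zeta|\leq2 .
\end{equation}

\step{Step 3. Proof of (1) and (2).}

Let $x\in X$, and use the rescaled coordinates at a point $p\in\Lambda$ with $|\zeta(x)|<1$. We have $|J|+|J'|\leq C|\xi|$. So if $|s(x)|_\psi$ is small enough, \eqref{eq:trans} gives $|\xi(x)|\geq c$. Put $t=\langle\zeta-\zeta(x),\xi(x)/|\xi(x)|\rangle$. The map $(t,f)$ has bounded first and second derivatives, and its Jacobian determinant at $x$ has modulus $|\xi(x)|$. By the inverse function theorem, it maps a small neighborhood of $x$ biholomorphically onto a polydisc of fixed radius about $(0,f(x))$, with uniform bounds for its derivative and that of its inverse. If $|f(x)|$ is small, this polydisc contains $(0,0)$, which proves (1). Taking $x=y\in\Gamma$ and dilating the polydisc gives the chart in (2). The function $-\log|e_p|_\psi$ is a potential of $\omega$ of size $O(1/k)$ on it.

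\step{Step 4. Construction of $\rho$.}

Fix a cutoff function $0\leq\chi(\zeta)\leq1$, equal to $1$ on $\{|\zeta|\leq1\}$ and supported in $\{|\zeta|<2\}$. For $p\in\Lambda$ let $\chi_p$ be this function in the rescaled coordinates at $p$, and put $\rho_p=\chi_p^2|J|^2$. The Levi form of $\rho_p$ in the direction $\xi$ is at least
\[
\chi_p^2|J'|^2-C\chi_p|J||J'|-C|J|^2
\ \geq\ \tfrac12\chi_p^2\big(|J|^2+|J'|^2\big)-C'|J|^2,
\]
where $C'$ also depends only on $n$. On $\Gamma\cap\{|\zeta|\leq2\}$ the vector $\xi$ spans $T\Gamma$, and $c\leq|\xi|\leq C$. Since $J=d\zeta_1(\xi)$, we obtain from \eqref{eq:trans}
\begin{equation}\label{eq:corrector}
dd^c\rho_p\geq c\chi_p^2\,dd^c|\zeta|^2-C\,dd^c|\zeta_1|^2\quad\text{on }T\Gamma .
\end{equation}

Let $\Lambda'$ be the set of $p\in\Lambda$ with $d_k(p,E)\leq2$. For large $k$ we have $\omega^n<\kappa^n\beta^n$ at every $p\in\Lambda'$, so the largest eigenvalue of $\beta(p)$ with respect to $\omega(p)$ exceeds $1/\kappa$. By the choice of $z_1$, it follows that on $\{|\zeta|\leq2\}$
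\[
dd^c|\zeta_1|^2\leq4\kappa k\beta,\qquad dd^c|\zeta|^2\geq k\omega .
\]
Sum \eqref{eq:corrector} over $p\in\Lambda'$. Each point of $X$ lies in at most $C$ of the supports, and $\sum_{p\in\Lambda'}\chi_p^2\geq1$ on $E$. Hence $\rho=(ck)^{-1}\sum_{p\in\Lambda'}\rho_p$ satisfies (4), with $C_0$ depending only on $n$. Finally, (3) holds because $\rho_p$ and $|s|^2_\psi$ have bounded derivatives in the rescaled coordinates.
\end{proof}

\section{Flat metrics near the curve}\label{sec:flat}

Given $\sigma>0$ and a tuple $s$ of sections of $L^k$, we consider the tubes
\[
\cN(a)=\{x\in X:\ |s(x)|_\psi<e^{-a\sigma k}\},\qquad a\geq1 .
\]

\begin{prop}\label{prop:flat}
For all $\sigma,M>0$ there is $\kappa>0$ with the following property. Let $\psi$ be smooth and strictly $\beta$-psh with $|\psi|\leq M$, put $\omega=\beta+dd^c\psi$, and let $W_0$ be an open set such that $\omega^n<\kappa^n\beta^n$ on $\overline{W_0}$. Then for every large $k$ there are $s\in H^0(X,L^k)^{\oplus(n-1)}$ with $|s|_\psi\leq e^{\sigma k}$, a Stein open set $T\subset X$ with $\cN(2n+2)\cap W_0\Subset T$, and a real function $V\in C^\infty(T)$, such that
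\[
\omega+dd^cV=0\ \text{ on }T,\qquad |V|\leq3\sigma\ \text{ on }\cN(2n+2)\cap W_0 .
\]
\end{prop}

\begin{proof}
With $C_0$ from Proposition \ref{prop:curve}, choose $\kappa$ such that $C_0\kappa\leq\frac14$ and $2C_0\kappa M\leq\sigma/2$. Choose open sets $W_0\Subset W_1\Subset W_2$ with $\omega^n<\kappa^n\beta^n$ on $\overline{W_2}$. Let $s,\Gamma,\rho$ be given by Proposition \ref{prop:curve} with $E=\overline{W_2}$. In this proof constants may depend on everything except $k$, and $k$ is large. Put $Y=\cN(1)\cap W_1$. Every point of $\overline Y$ is within $d_k$-distance $Ce^{-\sigma k}$ of $\Gamma\cap W_2$.

\step{Step 1. A small strictly psh function.}

Put $q_0=2(\rho-C_0\kappa\psi)$ and $q=q_0+|s|^2_\psi$. Then $|q_0|\leq\sigma/2+O(1/k)$ on $X$, so $|q|\leq\sigma$ on $\cN(1)$. Since $dd^c\psi=\omega-\beta$, Proposition \ref{prop:curve}(4) gives
\begin{equation}\label{eq:q0}
dd^cq_0=2(dd^c\rho+C_0\kappa\beta)-2C_0\kappa\omega\geq\tfrac32\omega
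\quad\text{on }T_y\Gamma,\quad y\in\Gamma\cap W_2 .
\end{equation}
The form $dd^cq_0$ is bounded on $X$ independently of $k$. At $y\in\Gamma$, the form $dd^c|s|^2_\psi$ is semipositive with kernel $T_y\Gamma$. By Proposition \ref{prop:curve}(2), it is at least $ck\omega$ on the orthogonal complement of $T_y\Gamma$. Hence $dd^cq\geq\frac43\omega$ on the whole space $T_yX$ for $y\in\Gamma\cap W_2$. The third derivatives of $q$ are $O(k^{3/2})$, so
\begin{equation}\label{eq:q}
dd^cq\geq\tfrac54\omega\quad\text{near }\overline Y .
\end{equation}

\step{Step 2. A small potential on the curve.}

By \eqref{eq:q0}, $q_0$ is strictly subharmonic on $\Gamma\cap W_2$, so this Riemann surface has no compact component. Exhaust it by an increasing sequence of smoothly bounded relatively compact open sets. On each of them solve $dd^cv=-\omega$ with boundary value $0$. The solutions are nonnegative and increase with the set. They are at most $2\sigma$, since $v+q_0$ is subharmonic and $|q_0|\leq\sigma$. By Harnack's theorem, their limit is a smooth function $v$ with
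\[
\omega+dd^cv=0,\qquad 0\leq v\leq2\sigma\qquad\text{on }\Gamma\cap W_2 .
\]

\step{Step 3. Local extensions and their cocycle.}

Let $\{y_i\}$ be a maximal $(c_0/8)$-separated subset of $\{y\in\Gamma:d_k(y,W_1)\leq1\}$. Put $U_i=U_{y_i}\subset W_2$ and $B_i=B_k(y_i,c_0/2)$. The balls $B_k(y_i,c_0/4)$ cover $Y$, and the $B_i$ have bounded overlap. So there is a partition of unity $\{\chi_i\}$ on $Y$, subordinate to $\{B_i\}$, with $|d\chi_i|\leq C\sqrt k$.

Let $\pi_i:U_i\to\Gamma\cap U_i$ be the retraction $(t,w)\mapsto(t,0)$, and let $\phi_i=O(1/k)$ be a potential of $\omega$ on $U_i$. The function
\[
v_i=(v+\phi_i)\circ\pi_i-\phi_i
\]
satisfies $\omega+dd^cv_i=0$ and $|v_i|\leq2\sigma+O(1/k)$ on $U_i$, and $v_i=v$ on $\Gamma\cap U_i$.

Let $x\in Y\cap B_i\cap B_j$. Take a ball $B$ of radius $c_0/4$ centered at $x$, in the rescaled coordinates at $x$. It lies in $U_l$ for every $l$ with $x\in B_l$. On $B$ the function $v_i-v_j$ is pluriharmonic and uniformly bounded, so it is the real part of a holomorphic function $H$. Define
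\[
g_{ij}(x)=H(x)-H(\pi_i(x)).
\]
This does not depend on the choice of $H$, and the same $H$ can be used at all points near $x$. So $g_{ij}$ is holomorphic. Since $\mathrm{Re}\,H=0$ on $\Gamma\cap B$, we have $\mathrm{Re}\,g_{ij}=v_i-v_j$, and $H$ is locally constant on $\Gamma\cap B$.

The points $\pi_l(x)$ with $x\in B_l$ are within $d_k$-distance $C|s(x)|_\psi$ of $x$. Any two of them are joined inside $\Gamma\cap B$ by a short segment in the $t$-disc of $U_i$. Hence we may replace $\pi_i(x)$ by any $\pi_l(x)$ in the definition of $g_{ij}(x)$. Together with Cauchy's estimates, this gives
\[
g_{ij}+g_{jl}=g_{il},\qquad |g_{ij}|\leq C|s|_\psi .
\]
Put $g_i=\sum_j\chi_jg_{ij}$ on $Y\cap B_i$. Then $g_i-g_j=g_{ij}$. So the forms $\dbar g_i$ glue to a $\dbar$-closed $(0,1)$-form $\alpha$ on $Y$, and
\begin{equation}\label{eq:alpha}
|g_i|\leq C|s|_\psi,\qquad|\alpha|\leq C\sqrt k\,|s|_\psi .
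\end{equation}

\step{Step 4. A Stein tube.}

Put $\Theta=|s|_\psi^2\,e^{2k(q+2n\sigma)}$. Since $dd^c\log|s|_\psi\geq-k\omega$, this smooth function is psh near $\overline Y$, by \eqref{eq:q}. We have $q\geq-\sigma$ on $X$ and $q\leq\sigma$ on $\cN(1)$, so
\begin{equation}\label{eq:tubes}
\cN(2n+1)\subset\{\Theta<1\}\subset\cN(2n-1).
\end{equation}
For $y\in\Gamma$ let $Z_y\subset U_y$ be the closed polydisc of radius $\frac12$. Cover the compact set $\overline{\cN(1)}\cap\partial W_1$ by the interiors of finitely many $Z_y$, each of which meets $\partial W_1$. With the union taken over these $y$, define
\[
T=\big(\{\Theta<1\}\cap W_1\big)\setminus\bigcup Z_y .
\]
Then $T\subset Y$ and $\overline T\subset W_1$. The diameters of the $Z_y$ tend to $0$ as $k\to\infty$. Hence $T$ contains all points of $\cN(2n+1)$ in a fixed neighborhood of $\overline{W_0}$. In particular, $\cN(2n+2)\cap W_0\Subset T$.

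On $\overline T\cap U_y$ the coordinate $w$ is exponentially small. So each boundary point of $T$ satisfies $\Theta=1$, or satisfies $|t|=\frac12$ in one of the chosen charts. Let $\lambda\geq0$ be smooth on $(\frac12,1)$, equal to $1/\log(2r)$ for $r$ near $\frac12$ and to $0$ for $r\geq\frac34$. The function $\lambda(|t|)$ on $T\cap U_y$ extends by zero to a smooth function $\lambda_y$ on $T$. It is psh where $|t|$ is close to $\frac12$, so its Levi form is bounded below. Thus
\[
\frac1{1-\Theta}+\sum_y\lambda_y+A_kq
\]
is a strictly psh exhaustion function of $T$ for a large constant $A_k$. Hence $T$ is Stein.

\step{Step 5. The global potential.}

Apply Lemma \ref{lem:dbar}(a) on $T$ to the trivial bundle with weight $e^{-Aq}$. By \eqref{eq:q}, the curvature condition holds for a constant $A$ independent of $k$, and $|q|\leq\sigma$ on $T$. So there is a smooth function $G$ on $T$ with $\dbar G=\alpha$ and $\|G\|_{L^2(T)}\leq C\|\alpha\|_{L^2(T)}$.

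Put $R=e^{-(2n-1)\sigma k}$ and $r=e^{-(2n+1)\sigma k}$. The set $\cN(2n-1)$ is covered by $O(k^n)$ charts $U_y$, and its volume in each is at most $Ck^{-n}R^{2n-2}$. By \eqref{eq:alpha} and \eqref{eq:tubes},
\[
\|G\|_{L^2(T)}\leq C\sqrt k\,R^n .
\]
Let $x\in\cN(2n+2)\cap W_0$, and let $y\in\Gamma$ be a nearest point. In the chart $U_y$, consider the polydisc centered at $x$ with radius $\frac14$ in $t$ and radii $cr$ in $w$. For a small constant $c$ it lies in $\cN(2n+1)$, hence in $T$. We dilate it to $\md^n$ and apply Lemma \ref{lem:dbar}(b). Since $R^nr^{1-n}=e^{-\sigma k}$, we obtain
\[
|G(x)|\leq C\big(k^{(n+1)/2}R^nr^{1-n}+R\big)\leq Ck^{(n+1)/2}e^{-\sigma k}.
\]

Finally, define $V=v_i-\mathrm{Re}\,(g_i-G)$ on $T\cap B_i$. These definitions agree on overlaps, because $\mathrm{Re}\,(g_i-g_j)=v_i-v_j$. The function $g_i-G$ is holomorphic, so $\omega+dd^cV=0$. On $\cN(2n+2)\cap W_0$ we have $|V|\leq2\sigma+o(1)$ as $k\to\infty$.
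\end{proof}

\section{Construction of the last section}\label{sec:last}

\begin{lem}\label{lem:periods}
Let $H$ be a holomorphic line bundle with a flat Hermitian metric on a Stein manifold $T$, and let $Q\Subset T$. For arbitrarily large integers $m$, there is a holomorphic section of $H^m$ near $\overline Q$ whose norm lies between $\frac12$ and $2$ on $Q$.
\end{lem}

\begin{proof}
Let $T_0\Supset Q$ be a regular sublevel set of a smooth strictly psh exhaustion of $T$. It is Stein, and $H_1(T_0,\mathbb Z)$ is finitely generated. The monodromy $\mu$ of $H$ lies in the compact Lie group $\mathrm{Hom}(H_1(T_0,\mathbb Z),U(1))$. So $\mu^m\to1$ along a sequence $m\to\infty$. For large $m$ in this sequence, $\mu^m=\exp(2\pi ia_m)$ with $a_m\in H^1(T_0,\mathbb R)$ and $a_m\to0$.

On a Stein manifold every class in $H^1(T_0,\mc)$ is represented by a closed holomorphic $1$-form. Fixing representatives of a basis, we represent $a_m$ by such forms $\theta_m$ tending to $0$ locally uniformly. On each component of $T_0$ fix a base point, and multiply a multivalued parallel unit section of $H^m$ by $\exp(-2\pi i\int\theta_m)$. The product is a single-valued holomorphic section, and its norm tends to $1$ locally uniformly.
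\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to obtain the two inequalities with $5\eps$ in place of $\eps$. Take $W,\gamma,\tau$ from Proposition \ref{prop:smooth}. Choose $\sigma>0$ with
\[
4\sigma\leq\gamma,\qquad(2n+20)\sigma\leq\eps .
\]
Let $\kappa$ be given by Proposition \ref{prop:flat} for this $\sigma$ and $M=\sup|\varphi|+\eps$. Let $\psi$ be given by Proposition \ref{prop:smooth} for $\delta=\kappa^n$, and put $\omega=\beta+dd^c\psi$. Choose an open set $W_0\Supset W$ with $\omega^n<\kappa^n\beta^n$ on $\overline{W_0}$. Fix a large $k$ with $e^{\eps k}\geq n$, and take $s=(s_1,\dots,s_{n-1})$, $T$ and $V$ from Proposition \ref{prop:flat}. All these data now remain fixed.

Put $Q=\cN(2n+2)\cap W_0$. The metric $|\cdot|_\psi e^{-V}$ on $L|_T$ is flat. By Lemma \ref{lem:periods} applied to $L^k$, for arbitrarily large multiples $N$ of $k$ there is a holomorphic section $e_N$ of $L^N$ near $\overline Q$ with
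\begin{equation}\label{eq:eN}
\tfrac12e^{-3\sigma N}\leq|e_N|_\psi\leq2e^{3\sigma N}\quad\text{on }Q .
\end{equation}
Choose $\chi\in C_c^\infty(Q)$ with $0\leq\chi\leq1$ and $\chi=1$ near $\overline{\cN(2n+3)}\cap\overline W$. Define
\[
\Psi=\max\Big\{\tau-\psi,\ \frac1{2k}\log|s|_\psi+(n+6)\sigma\Big\},
\qquad
S'=S\cap\big\{|s|_\psi\leq e^{-(2n+20)\sigma k}\big\}.
\]
The function $\Psi$ is continuous and has the following properties.
\begin{enumerate}
\item[(i)] $\omega+dd^c\Psi\geq c\omega$ for some $c>0$, since both entries of the maximum satisfy such an inequality.
\item[(ii)] $\Psi\leq\max\{2\eps,(n+7)\sigma\}=2\eps$ on $X$.
\item[(iii)] $\Psi\geq4\sigma$ on $\supp d\chi$. Indeed, a point of this set lies outside $W$ or outside $\cN(2n+3)$. In the first case the first entry is at least $\gamma$, and in the second case the second entry is at least $9\sigma/2$.
\item[(iv)] $\Psi\leq-4\sigma$ on $S'$, since both entries are at most $-4\sigma$ there.
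\end{enumerate}

By (i), Lemma \ref{lem:dbar}(a) applies to $L^N$ with the metric $|\cdot|_\psi e^{-N\Psi}$ when $N$ is large. By (iii) and \eqref{eq:eN}, there is a smooth section $u_N$ with
\[
\dbar u_N=\dbar(\chi e_N),\qquad
\int_X|u_N|_\psi^2\,e^{-2N\Psi}\,\omega^n\leq Ce^{-2\sigma N}\leq1 .
\]
Then $t_N=\chi e_N-u_N$ is a global holomorphic section of $L^N$. By (ii) and \eqref{eq:eN}, its $L^2$ norm for $|\cdot|_\psi$ is at most $Ce^{2\eps N}$. We apply the mean value inequality on balls of a small fixed radius, on which the local weights of the metric oscillate very little. For large $N$ it gives
\[
|t_N|_\psi\leq e^{3\eps N}\quad\text{on }X .
\]
On a fixed neighborhood of the compact set $S'$ we have $\chi=1$, so that $u_N$ is holomorphic, and $\Psi\leq-7\sigma/2$ by (iv). The mean value inequality gives $|u_N|_\psi\leq Ce^{-13\sigma N/4}$ on $S'$. By \eqref{eq:eN}, for large $N$,
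\[
|t_N|_\psi\geq\tfrac14e^{-3\sigma N}\geq e^{-\eps N}\quad\text{on }S' .
\]

Consider the $n$-tuple $\tilde s=(s_1^{N/k},\dots,s_{n-1}^{N/k},t_N)$ of sections of $L^N$. On $S\setminus S'$ we have $|s|_\psi\geq e^{-\eps k}$, so some component of $s$ has norm at least $e^{-2\eps k}$. Therefore
\[
|\tilde s|_\psi\leq ne^{3\eps N}\ \text{ on }X,\qquad
|\tilde s|_\psi\geq e^{-2\eps N}\ \text{ on }S .
\]
Since $|\psi-\varphi|\leq\eps$, for large $N$ we get $|\tilde s|_\varphi<e^{5\eps N}$ on $X$ and $|\tilde s|_\varphi>e^{-5\eps N}$ on $S$. These strict inequalities persist under small perturbations of $\tilde s$. As $L^N$ is very ample for large $N$, a generic perturbation has finitely many common zeros.
\end{proof}

\section{Lemniscates, Julia sets and the homogeneous equation}\label{sec:appl}

On $\pp^n$ we take $L=\mathcal O(1)$ with the Fubini-Study metric. Thus $\beta=dd^c\ell$ on $\mc^n$, where $\ell=\frac12\log(1+|z|^2)$. Sections of $L^d$ are polynomials $P$ of degree at most $d$, and $|P|_\varphi=|P|e^{-d(\ell+\varphi)}$. Recall that $\{V_K=0\}$ is the polynomial hull of $K$, and that $V_K$ is continuous if $K$ is a finite union of closed balls \cite{Kl}. The next lemma is well known, and we include its short proof.

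\begin{lem}\label{lem:green}
If $V_K$ is continuous, then $V_K-\ell$ extends to a continuous $\beta$-psh function $\varphi_K$ on $\pp^n$, and $\supp\MA(\varphi_K)\subset K$.
\end{lem}

\begin{proof}
The function $V_K-\ell$ is bounded, so it extends to a bounded $\beta$-psh function $\varphi_K$. Take smooth $\beta$-psh functions $\varphi_j\searrow\varphi_K$. By Dini's theorem, $\varphi_j+\ell\leq\eps_j$ on $K$ with $\eps_j\to0$. The definition of $V_K$ gives $\varphi_j-\eps_j\leq\varphi_K$ on $\mc^n$, hence on $\pp^n$. So the convergence is uniform. The measure $\MA(\varphi_K)$ vanishes on $\mc^n\setminus K$, and it does not charge the hyperplane at infinity because $\varphi_K$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lemniscate}]
Suppose first that $V_K$ is continuous; polynomial convexity is not needed for this part. Apply Theorem \ref{thm:main} to $\varphi_K$ and $S=\pp^n\setminus\{V_K<\eps\}$. We obtain arbitrarily large $d$ and a polynomial map $P$ of degree at most $d$ such that
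\[
\tfrac1d\log|P|\leq V_K+\eps\ \text{ on }\mc^n,\qquad
\tfrac1d\log|P|\geq V_K-\eps\ \text{ on }\{V_K\geq\eps\}.
\]
The set $S$ contains the hyperplane at infinity, so $P$ is regular of degree $d$. Since $\|P\|\leq|P|\leq\sqrt n\|P\|$, we get $|\frac1d\log^+\|P\|-V_K|\leq2\eps$ on $\mc^n$ for large $d$.

Now let $K$ and $U$ be as in the theorem. The set $K$ has a basis of polynomially convex compact neighborhoods. So there is a finite union $K'\supset K$ of closed balls whose polynomial hull lies in $U$. Then $V_{K'}\geq4a$ outside $U$ for some $a>0$. By the first part, there are regular maps $P$ of arbitrarily large degree $d$ with
\begin{equation}\label{eq:lemn}
\big|\tfrac1d\log^+\|P\|-V_{K'}\big|\leq a\quad\text{on }\mc^n .
\end{equation}
The map $e^{-2ad}P$ has norm at most $e^{-ad}$ on $K'$ and at least $e^{ad}$ outside $U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:julia}]
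Take $K'$ and $a$ as above. After a translation, $0$ is an interior point of $K'$. Put $f=e^{-2ad}P$, with $P$ as in \eqref{eq:lemn} and $d$ large. Since $\|f\|\leq e^{-ad}$ on $K'$, we have $f(K')\subset K'$, and hence $K\subset K_f$. If $V_{K'}(z)\geq4a$, then
\[
\log\|f(z)\|\geq d\,(V_{K'}(z)-3a)\geq\tfrac d4V_{K'}(z).
\]
We have $V_{K'}\geq\log\|\cdot\|-C$ with $C$ independent of $d$. So for large $d$, $V_{K'}(f(z))\geq2V_{K'}(z)$ at all such points $z$. Their orbits are unbounded, which proves $K_f\subset U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $K\subset\Omega$ be compact, and let $S\subset K\setminus\supp(dd^cu)^n$ be compact. Choose a finite union $K'\subset\Omega$ of closed balls containing $K$ in its interior. Its polynomial hull lies in $\Omega$, so $\{V_{K'}\leq2a\}\subset\Omega$ for some $a>0$. Take an integer $m$ with $ma>|u|$ on this compact set. Define
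\[
\tilde u=\max\{u/m,\ V_{K'}-a\}\ \text{ on }\{V_{K'}<2a\},\qquad
\tilde u=V_{K'}-a\ \text{ elsewhere}.
\]
Then $\tilde u$ is continuous and psh on $\mc^n$, and equals $u/m$ on $K'$. By Lemma \ref{lem:green}, $\tilde u-\ell$ extends to a continuous $\beta$-psh function on $\pp^n$. Its Monge-Amp\`ere measure vanishes near $S$.

Theorem \ref{thm:main} gives arbitrarily large $k$ and a polynomial map $P$ with $\frac mk\log|P|\leq u+\eps$ on $K$ and $\frac mk\log|P|\geq u-\eps$ on $S$. For $F=(P_1^m,\dots,P_n^m)$ we have $\frac1k\log|F|=\frac mk\log|P|+O(m/k)$. The first assertion follows by letting $\eps\to0$, while $K$ exhausts $\Omega$ and $S$ exhausts $\Omega\setminus\supp(dd^cu)^n$. The second follows from \eqref{eq:PL}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geodesic}]
Choose $0<b<b'<a$ with $\overline{A'}\subset\{|\log|t||<b\}$. For a large integer $m$, the function $g(t)=m\big(|\log|t||-\frac{b+b'}2\big)$ is smaller than $\Phi$ where $|\log|t||\leq b$ and larger than $\Phi$ where $|\log|t||=b'$. Let $\tilde\Phi$ equal $\max\{\Phi,g\}$ where $|\log|t||<b'$, and $g$ elsewhere on $X\times\mc^*$. Then
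\[
\tilde\Phi-m\log(|t|+|t|^{-1})
\]
extends continuously to $X\times\pp^1$. It is psh with respect to $\beta+m\,dd^c\log(1+|t|^2)$, the first Chern form of $L\boxtimes\mathcal O(2m)$.

Apply Theorem \ref{thm:main} in dimension $n+1$ with $S=X\times\overline{A'}$. It gives a polynomial $p(t)$ with coefficients in $H^0(X,L^k)^{\oplus(n+1)}$ such that $s_t=t^{-mk}p(t)$ satisfies $|\frac1k\log|s_t|_{h_0^k}-\Phi|\leq\eps$ on $S$. In particular $s_t$ has no zero for $t\in A'$. The morphism $X\to\pp^n$ that it defines is finite, because $L$ is ample. The form $\beta+\frac1kdd^c\log|s_t|_{h_0^k}$ on $X\times A'$ is pulled back from $\pp^n$, so its $(n+1)$-th power vanishes.
\end{proof}

\section{The residual mass as a limit of degrees}\label{sec:mass}

We use the following facts about the classes $\mathcal E_0\subset\mathcal F\subset\mathcal E$ on $\mb^n$, all from \cite{Ce}. Every negative psh function is a decreasing limit of functions in $\mathcal E_0\cap C(\overline{\mb^n})$, and the Monge-Amp\`ere operator on $\mathcal E$ is continuous along decreasing sequences. A function in $\mathcal E$ agrees on any given compact set with a function in $\mathcal F$, and functions in $\mathcal F$ have finite total mass. If $u\in\mathcal F$ and $v$ is psh with $u\leq v\leq0$, then $v\in\mathcal F$, and integration by parts gives
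\begin{equation}\label{eq:mono}
\int(-w)(dd^cv)^n\leq\int(-w)(dd^cu)^n\qquad\text{for all }w\in\mathcal E_0 .
\end{equation}

We also use Stokes' formula in the following form. Let $\chi$ be a radial cutoff function, equal to $1$ near $0$, with $d\chi$ supported in an open spherical shell. If $u$ has a well-defined Monge-Amp\`ere measure and is continuous on the shell, then
\begin{equation}\label{eq:stokes}
\int\chi\,(dd^cu)^n=\int u\,dd^c\chi\wedge(dd^cu)^{n-1}.
\end{equation}
The right-hand side depends only on the restriction of $u$ to the shell, and it is continuous under uniform convergence there.

\begin{proof}[Proof of Theorem \ref{thm:mass}]
The proof has three steps.

\step{Step 1. $\limsup_{r\to0}D_r(\varphi)\leq\nu_n(\varphi)$.}

Choose $u\in\mathcal F$ with $u=\varphi-1$ on $\overline{\mb^n_{1/2}}$. Let $r<\frac12$, and let $(c,F)$ be admissible in the definition of $D_r(\varphi)$. The function $v=\max\{c\log|F|,u\}$ belongs to $\mathcal F$ and equals $c\log|F|$ on $\mb^n_{1/2}\setminus\mb^n_r$. By \eqref{eq:PL} and \eqref{eq:stokes}, its mass on $\overline{\mb^n_r}$ is $c^n\deg F$. So \eqref{eq:mono} gives
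\[
c^n\deg F\leq\int_{\mb^n}\min\Big\{1,\frac{\log|z|}{\log r}\Big\}(dd^cu)^n .
\]
By dominated convergence, the right-hand side tends to $\nu_n(u)=\nu_n(\varphi)$ as $r\to0$.

\step{Step 2. $D_r(\varphi)\geq\nu_n(\varphi)$ for every $r$.}

Take $\varphi_j\in\mathcal E_0\cap C(\overline{\mb^n})$ decreasing to $\varphi$. Put $B=\mb^n_{r/2}$ and
\[
g_j=\sup\{u\in\mathrm{PSH}(\mb^n):\ u\leq0,\ u\leq\varphi_j\text{ on }\overline B\}.
\]
The upper semicontinuous regularization of $g_j$ equals $\varphi_j$ on $B$, and so on $\overline B$, since $B$ is not thin at its boundary points. Hence $g_j$ is psh. It satisfies $\varphi_j\leq g_j\leq0$ and is maximal outside $\overline B$. It is also continuous on $\overline{\mb^n}$. Indeed, as in Lemma \ref{lem:green}, Dini's theorem on $\overline B$ shows that any sequence in $\mathcal E_0\cap C(\overline{\mb^n})$ decreasing to $g_j$ converges uniformly. Let $m_j$ be the total Monge-Amp\`ere mass of $g_j$. Since $g_j=\varphi_j$ on the open set $B$,
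\[
\liminf_{j\to\infty}m_j\geq\liminf_{j\to\infty}\int_B(dd^c\varphi_j)^n\geq\int_B(dd^c\varphi)^n\geq\nu_n(\varphi).
\]

Fix $j$. Choose $\lambda\in(\frac23,1)$ so close to $1$ that $u(z)=g_j(\lambda z)$ satisfies $u\geq g_j-\frac12$ on $\overline{\mb^n}$. The function $u$ is continuous, psh and nonpositive on $\mb^n_{1/\lambda}$. Its Monge-Amp\`ere measure has mass $m_j$ and compact support in $\mb^n_{3r/4}$.

Let $F_i$ and $k_i$ be given by Theorem \ref{thm:local} for $u$, and put $\tilde F_i=e^{-k_i/4}F_i$. For large $i$ we have $|\tilde F_i|<1$ on $\overline{\mb^n}$, and
\[
k_i^{-1}\log|\tilde F_i|\geq u-\tfrac12\geq\varphi-1\quad\text{on }\mb^n\setminus\mb^n_{3r/4}.
\]
Since $u$ is finite, $\tilde F_i$ has no zero on that set. So the pair $(1/k_i,\tilde F_i)$ is admissible. By \eqref{eq:PL} and \eqref{eq:stokes}, $k_i^{-n}\deg\tilde F_i\to m_j$. Hence $D_r(\varphi)\geq m_j$, and we let $j\to\infty$.

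\step{Step 3. The last assertion.}

Under the additional hypotheses, $\max\{\varphi,-j\}$ is continuous. For large $j$ it equals $\varphi$, and has zero mass, near any given compact subset of $\mb^n\setminus\{0\}$. Theorem \ref{thm:local} and a diagonal argument give polynomial maps $F_j$ and integers $k_j$ with $k_j^{-1}\log|F_j|\to\varphi$ locally uniformly on $\mb^n\setminus\{0\}$. For large $j$ the map $F_j$ has no zero on a fixed shell around $\partial\mb^n_{1/2}$, so it has finitely many zeros in $\mb^n_{1/2}$. By \eqref{eq:PL} and \eqref{eq:stokes}, their number divided by $k_j^n$ tends to $\nu_n(\varphi)$.
\end{proof}

\end{document}
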